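# The sharp $\nu^{1/3}$ stability threshold for Couette flow on unbounded domains, without derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 2D Navier–Stokes equations near Couette flow on the plane, the half-plane and the infinite channel, with Navier boundary conditions. We prove enhanced dissipation and inviscid damping for bounded, localized vorticity of size $c\nu^{1/3}$. There is no logarithmic loss, and no derivative, sign or cancellation is assumed. We show that the size $\nu^{1/3}$ is optimal in this class, up to a constant, on all three domains. On the plane we also prove frequency-by-frequency estimates for $W^{4,1}$ data of size $c\nu^{1/3}$. This solves an open problem of Li, Liu and Zhao.

## 1. Introduction

Let $D$ be $\mathbb R$, $(0,\infty)$ or $(-1,1)$, and let $0<\nu\le1$. A vorticity perturbation of the Couette flow $(y,0)$ on $\mathbb R\times D$ solves
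$$
\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=(u^1,u^2)=(-\partial_y\psi,\partial_x\psi),\qquad \Delta\psi=\omega, \tag{1}
$$
with $\omega(0)=\omega_0$ and $\omega=\psi=0$ on $\mathbb R\times\partial D$. A subscript $k$ denotes the Fourier transform in $x$, and $\langle a\rangle=(1+|a|^2)^{1/2}$.

### 1.1 Previous results

Fix $m\in(\frac12,1)$ and $J\ge1$. Put $\lambda(k)=\min(\nu^{1/3}|k|^{2/3},k^2/\nu)$ and
$$
\mathcal M_i(t)=\langle c\lambda(D_x)t\rangle^J\langle D_x\rangle^m\langle D_x/\nu\rangle^{-i/3}\partial_y^i,\qquad 
\|\omega_0\|_{AB}=\sum_{i=0,1}\|\mathcal M_i(0)\omega_0\|_2+\|\omega_{0,k}\|_{L^\infty_kL^2_y}.
$$
On the plane and the half-plane, Arbon and Bedrossian [1] proved that
$$
\sum_{i=0,1}\Big(\|\mathcal M_i\omega\|_{L^\infty_tL^2}+\|\mathcal M_i\partial_xu\|_{L^2_tL^2}\Big)+\|\omega_k\|_{L^\infty_{t,k}L^2_y}+\|ku_k\|_{L^\infty_kL^2_{t,y}}\le C\epsilon \tag{2}
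$$
whenever $\epsilon=\|\omega_0\|_{AB}\ll\nu^{1/2}(1+\log^{1/2}(1/\nu))^{-1}$. They proved an analogous result in the channel. To our knowledge, the best results since then are the following.

* **Plane.** Li, Liu and Zhao [2] removed the logarithm. They also proved stability, for any $\delta>0$ and small $\nu$, under the assumption
$$\|\langle \nabla\rangle^6\langle 1/D_x\rangle^4\omega_0\|_{2}+\|\langle \nabla\rangle^5\langle 1/D_x\rangle^4\omega_0\|_{1}\le\nu^{1/3+\delta}.$$
This forces high-order vanishing at $k=0$, and excludes a Gaussian, for example. They asked [2, Remark 1.3] whether data of size $\epsilon\ll\nu^{1/3}$ in $H^n\cap W^{n,1}\cap\dot H^{-1}$, for some large $n$, satisfy
$$
\|e^{c\nu^{1/3}|D_x|^{2/3}t}\omega\|_{L^\infty_tL^2}+\|e^{c\nu^{1/3}|D_x|^{2/3}t}\partial_xu\|_{L^2_tL^2}\le C\epsilon. \tag{3}
$$
* **Channel.** Liang, Wu and Zhai [3] removed the logarithm. Chen, Li and Miao [4] reached size $c\nu^{1/3}$ in $H^3\cap L^1_xH^3_y$. They obtain $L^2_t$ inviscid damping and a frequency-dependent decay weight of order less than $1/16$.
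* **Half-plane.** The best threshold is still that of [1]. The exponent $1/3$ is conjectured in [4]. Long-time asymptotics are studied in [5].

For periodic $x$, the exponent $1/3$ for Sobolev data is due to Masmoudi and Zhao [6]. On the plane and in the channel, Guo and Luo [7] proved damping and non-damping results for the Euler equations with bounded vorticity. They note that these rule out the viscous exponent $0$ in some of the classes above. We know of no earlier lower bound matching $1/3$ on these domains.

### 1.2 New results

Define
$$
\|\omega_0\|_X=\|\omega_0\|_{L^1}+\sum_{j\in\mathbb Z}\|\omega_0\|_{L^\infty([j,j+1]\times D)},\qquad \|\omega\|_*=\operatorname*{ess\,sup}_x\int_D|\omega(x,y)|\,dy .
$$
The space $X$ contains $W^{2,1}$ and all bounded functions with bounded support.

**Theorem 1 (stability).** *There are absolute constants $c,C>0$ such that the following holds on each of the three domains. If $\epsilon=\|\omega_0\|_X\le c\nu^{1/3}$, then for all $t>0$ and $1\le q\le\infty$,*
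$$
\|\omega(t)\|_{q}\le\frac{C\epsilon}{(1+\nu t^3)^{\frac12(1-\frac1q)}},\qquad \|\omega(t)\|_*\le\frac{C\epsilon}{t},\qquad \|u(t)\|_\infty\le C\epsilon\,\frac{\log(2+t)}{1+t}. \tag{4}
$$

The first bound is enhanced dissipation on the time scale $\nu^{-1/3}$. The last is inviscid damping, uniform in $\nu$. For $1\le t\le\nu^{-1}$, the first two rates are those of the linearized problem on the plane with Gaussian data.

**Theorem 2 (sharpness).** *There is an absolute $c_0>0$ such that the following holds on each of the three domains. For every $\epsilon\in(0,1]$ there is $\omega_0\in C_c^\infty$ with $\|\omega_0\|_X\le3\epsilon$ whose solution satisfies*
$$
\|\omega(t)\|_\infty\ge c_0\epsilon,\qquad \|\omega(t)\|_2\ge c_0\epsilon^{3/2},\qquad \|\omega(t)\|_*\ge c_0\epsilon^2\qquad\text{for }0\le t\le c_0\epsilon^2/\nu .
$$

Take $\epsilon=K\nu^{1/3}$ and $t=c_0K^2\nu^{-1/3}$. Then the first bound in (4), with $q=\infty$, and the second bound each require $C\gtrsim K^3$. So **the threshold in $X$ is exactly $\nu^{1/3}$**. The same example shows that the exponent $1/2$ cannot be lowered in the norm $\|\cdot\|_{AB}$ (Remark 7). A change of norm is therefore necessary.

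Fix $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ such that the translates $\chi_j(x)=\chi(x-j)$ sum to $1$. Define
$$
\|\omega_0\|_Y=\sum_j\|\chi_j\omega_0\|_{H^3},\qquad \mathcal A=\exp\big(\sqrt{\nu t^3/12}\,|D_x|\big),\qquad \Gamma=\big(1+D_x^2+(D_y+tD_x)^2\big)^{1/2}.
$$
Since $W^{1,1}(\mathbb R^2)\subset L^2$, we have $\|\omega_0\|_Y\lesssim\|\omega_0\|_{W^{4,1}}$.

**Theorem 3 (frequency-wise estimates).** *Let $D=\mathbb R$. There are absolute $c,C>0$ such that, if $\omega_0\in L^1$ and $\epsilon=\|\omega_0\|_Y\le c\nu^{1/3}$, then*
$$
\|\mathcal A\Gamma^3\omega(t)\|_2+(1+t)\|\mathcal A\Gamma^2\partial_xu(t)\|_2\le C\epsilon\qquad(t\ge0), \tag{5}
$$
$$
\|(\mathcal A\omega)_k\|_{L^\infty_{t,k}L^2_y}+\|k(\mathcal Au)_k\|_{L^\infty_kL^2_{t,y}}\le C\epsilon. \tag{6}
$$
*In particular, (2) holds with $C=C(J)$, and (3) holds.*

Thus every estimate in the main theorem of [1] holds at size $c\nu^{1/3}$ in $Y$. The question in [2] has a positive answer with $n=4$, and the $\dot H^{-1}$ condition is unnecessary. The norm in the $\nu^{1/3+\delta}$ theorem of [2] dominates the $W^{4,1}$ norm, so Theorem 3 improves both its size and its data class.

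We do not claim that $1/3$ is optimal in the smoother class $Y$. We prove frequency-wise estimates only on the plane.

### 1.3 Method and conventions

The shear stretches a vertical strip of vorticity into a sheet of thickness $1/t$. This suggests $\|\omega\|_*\lesssim\epsilon/t$, the analogue of the dispersive estimate of Bardos and Degond [8] for Vlasov–Poisson. We prove it using a Gaussian barrier around a curve carried by the large-scale velocity. The Biot–Savart law then costs a logarithm, which we remove with an interior hypoelliptic estimate.

Theorem 2 is a quantitative viscous version of the Hamiltonian argument of Guo and Luo [7]. Related thin steady vortices appear in [9]. Theorem 3 is proved independently, with an analytic weight in the spirit of Foias and Temam [10].

Implicit constants are absolute unless indicated. We use the following standard facts. For $\omega_0\in L^1\cap L^\infty$, (1) has a global solution with non-increasing $L^q$ norms and $\nabla\omega\in L^2_tL^2$. For $\omega_0\in C_c^\infty$ it is smooth and decays rapidly. On the plane, Sobolev regularity persists. The Biot–Savart operator maps $L^{4/3}$ to $L^4$, so two solutions satisfy
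$$\tfrac{d}{dt}\|\omega-\tilde\omega\|_{4/3}\lesssim\|\nabla\omega\|_2\|\omega-\tilde\omega\|_{4/3}.$$
This gives uniqueness and continuous dependence in $L^{4/3}$.

Truncation and mollification increase the $X$ norm by a factor of at most $3$. By Fatou's lemma it therefore suffices to prove Theorem 1 for $0\ne\omega_0\in C_c^\infty(\mathbb R\times D)$. We assume this in Sections 2–5, and write
$$
\mathcal L=\partial_t+y\partial_x+u\cdot\nabla-\nu\Delta,\qquad \delta_\xi\theta(x,y)=\theta(x+\xi,y)-\theta(x,y).
$$

## 2. The velocity, scale by scale

Fix an even $\varphi\in C_c^\infty$ supported in $1\le|k|\le2$, with $\int_0^\infty\varphi(r)\,dr/r=1$. Put $u_r=\varphi(rD_x)u$.

**Lemma 4.** *On each domain, for all $r>0$,*
$$
\|u_r\|_\infty+r\|\partial_xu_r\|_\infty\lesssim\min\big\{r\|\omega\|_\infty,\ \|\omega\|_*,\ r^{-1}\|\omega\|_1\big\}, \tag{7}
$$
$$
\|u_r\|_\infty\lesssim\int_{\mathbb R}\frac{\|\delta_\xi\omega\|_*}{r(1+|\xi|/r)^2}\,d\xi . \tag{8}
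$$

*Proof.* Let $d_-=\min(y,y')-\inf D$ and $d_+=\sup D-\max(y,y')$. With the convention $e^{-\infty}=0$, the Dirichlet Green function of $k^2-\partial_y^2$ for $k>0$ is
$$
G_k(y,y')=\frac{e^{-k|y-y'|}}{2k}\,\frac{(1-e^{-2kd_-})(1-e^{-2kd_+})}{1-e^{-2k|D|}} .
$$
The derivative $\partial_yG_k$ is obtained from $\pm kG_k$ by changing one factor $1-e^{-2kd_\pm}$ to $1+e^{-2kd_\pm}$.

Both $kG_k$ and $\partial_yG_k$ are holomorphic in the sector $|\arg k|<\pi/4$, and are bounded there by $Ce^{-|y-y'|\operatorname{Re}k}$. In the channel this uses $|1-e^{-2kd_\pm}|\lesssim\min(1,|k|)\lesssim|1-e^{-4k}|$. By Cauchy's estimates, their $n$-th derivatives in $k>0$ are at most $C_nk^{-n}e^{-ck|y-y'|}$. Negative $k$ is handled by $G_{-k}=G_k$.

Invert the Fourier transform and integrate by parts twice in $k$. This gives
$$u_r(x,y)=\iint K_r(\xi,y,y')\,\omega(x+\xi,y')\,d\xi\,dy',$$
where
$$
|K_r|+r|\partial_\xi K_r|\lesssim\frac{e^{-c|y-y'|/r}}{r(1+|\xi|/r)^2},\qquad \int K_r\,d\xi=0 .
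$$
The size bound gives (7). The cancellation lets us replace $\omega(x+\xi,y')$ by $\delta_\xi\omega(x,y')$, which gives (8). ∎

In particular, $u=\int_0^\infty u_r\,dr/r$ and $\int_0^\infty\|u_r\|_\infty\,dr/r\lesssim\epsilon$. Define
$$
\ell(t)^2=1+2\nu\Big(t+\frac{t^3}{3}\Big)\approx1+\nu t^3,\qquad \bar u=\int_{\ell(t)}^\infty u_r\,\frac{dr}{r},
$$
$$
\beta(t)=\frac{\|u\|_\infty+(1+t)\|u-\bar u\|_\infty}{\ell}+(1+t)\|\partial_x\bar u\|_\infty .
$$
The field $\bar u$ is the convolution in $x$ of $u$ with a rescaled Schwartz function. Let $\bar\omega$ be the same convolution of $\omega$. Then $\bar u^2=0$ on the boundary, and $\partial_y\bar u=(\partial_x\bar u^2-\bar\omega,\,-\partial_x\bar u^1)$. Hence
$$
\|\nabla\bar u^2\|_\infty=\|\partial_x\bar u\|_\infty,\qquad |\bar u(P)-\bar u(P')|\lesssim\|\partial_x\bar u\|_\infty|P-P'|+\|\omega\|_* . \tag{9}
$$

## 3. A Gaussian barrier

**Lemma 5.** *There is an absolute $\beta_0\in(0,\frac12]$ with the following property. Suppose that*
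$$
\int_0^{t_*}\beta\,dt\le\beta_0 . \tag{10}
$$
*Let $\theta$ be a bounded classical solution of $\mathcal L\theta=0$ that vanishes on the boundary, with $|\theta(0)|\le a\mathbf 1_{|x-j|\le1}$. Then there is a function $g(t,y)$ with $\partial_yg\ge t/2$ such that, for $t\le t_*$,*
$$
|\theta(t,x,y)|\le\frac{Ca}{\ell(t)}\exp\Big(-\frac{(x-g(t,y))^2}{C\ell(t)^2}\Big).
$$

*Proof.* **Step 1: the curve.** Extend $\bar u^2$ by zero to $\mathbb R^2$, and mollify it in $y$ at scale $1$. Call the result $v$. All spatial derivatives of $v$ are bounded, and (9) gives
$$
\|\nabla v\|_\infty+\|v-\bar u^2\|_\infty\lesssim\frac{\beta}{1+t}. \tag{11}
$$
Let $g$ solve, for $y\in\mathbb R$,
$$
\partial_tg+v(t,g,y)\,\partial_yg-\nu\partial_y^2g=y,\qquad g(0,y)=j .
$$
For $\tilde g=g-j-ty$ this is a semilinear heat equation with zero data. Its nonlinearity is smooth in $(y,\tilde g,\partial_y\tilde g)$ and is bounded by $\|v\|_\infty(t+|\partial_y\tilde g|)$. So it has a classical solution on $[0,t_*]$, bounded together with its $y$-derivatives.

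The function $q=\partial_yg-t$ satisfies
$$
\partial_tq+v\,\partial_yq-\nu\partial_y^2q=-(v_x\,\partial_yg+v_y)\,\partial_yg,\qquad q(0)=0 .
$$
As long as $\|q\|_\infty\le1+t$, the right side is at most $C\beta(t+\|q\|_\infty)$ in absolute value. The maximum principle and Gronwall's inequality give
$$
\|q(t)\|_\infty\le t\,b(t),\qquad b(t):=\frac Ct\int_0^ts\,\beta(s)\,ds\le C\beta_0 .
$$
Fix $\beta_0$ so that $b\le\frac12$. By continuity the bound holds on all of $[0,t_*]$, and $t/2\le\partial_yg\le3t/2$. By Fubini's theorem,
$$
\int_0^{t_*}\frac{b(t)}{t}\,dt\lesssim\beta_0 . \tag{12}
$$

Put $w=x-g(t,y)$. The equation for $g$ gives
$$\mathcal Lw=u^1-\big(u^2(t,x,y)-v(t,g,y)\big)\partial_yg .$$
By (11) and the definition of $\beta$,
$$
|\mathcal Lw|\lesssim\beta\,(\ell+|w|),\qquad |\nabla w|^2=(1+t^2)(1+\mu)\quad\text{with }|\mu|\le3b. \tag{13}
$$

**Step 2: the barrier.** Let $h=C_1(\beta+b/t)$, with $C_1$ to be chosen, and let $H=2\int_0^th$. Define $\sigma(t)$ by
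$$
\sigma\dot\sigma=\nu(1+t^2)+h\sigma^2,\qquad\sigma(0)=1 .
$$
Since $\ell\dot\ell=\nu(1+t^2)$, we have $\ell^2\le\sigma^2\le e^H\ell^2$. In particular $\nu(1+t^2)/\sigma^2\le3/(2t)$.

Set $Z=w/\sigma$ and $F=\sigma^{-1}\exp(H-Z^2/2)$. A direct computation gives
$$
\frac{\mathcal LF}{F}=h(1+Z^2)-\frac{\nu(1+t^2)}{\sigma^2}\,\mu\,(Z^2-1)-\frac{Z}{\sigma}\,\mathcal Lw .
$$
By (13), the last two terms are at most $C(\beta+b/t)(1+Z^2)$ in absolute value, with $C$ independent of $C_1$. So $\mathcal LF\ge0$ for a large absolute $C_1$.

We have $|\theta|\le2aF$ at $t=0$ and on the boundary. Both functions are bounded and the drift grows at most linearly, so the comparison principle gives $|\theta|\le2aF$ on $[0,t_*]$. Finally, $H\lesssim1$ by (10) and (12). ∎

## 4. Interior regularity in $x$

**Lemma 6.** *Assume (10), let $0<t\le t_*$, and put*
$$
U=\sup_{t/2\le s\le t}\big(\|u-\bar u\|_\infty+\ell\|\partial_x\bar u\|_\infty+\|\omega\|_*\big)(s),\qquad V=1+U\sqrt{t/\nu}.
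$$
*Let $\theta$ be a classical solution of $\mathcal L\theta=0$ with $|\theta|\le a$. If $0<\kappa\le1$, $\operatorname{dist}(y,\partial D)\ge4\kappa\sqrt{\nu t}$ and $|\xi|\le\ell(t)$, then*
$$
|\delta_\xi\theta(t,x,y)|\lesssim aV\Big(\frac{|\xi|}{\kappa^3\sqrt{\nu t^3}}\Big)^{1/6}.
$$
*On the plane the distance condition is void.*

*Proof.* Let $S(s)$ be the semigroup generated by $\nu\Delta-y\partial_x$ on $\mathbb R^2$. Its kernel, which goes back to Kolmogorov, is
$$
\mathsf g_{2\nu s}(y-y')\ \mathsf g_{2\nu s(1+s^2/12)}\big(x-x'-\tfrac s2(y+y')\big),
$$
where $\mathsf g_\alpha$ is the centred Gaussian density of variance $\alpha$. Differentiating the kernel gives
$$\|\partial_x^iS(s)\nabla^nF\|_\infty\lesssim(\nu s^3)^{-i/2}(\nu s)^{-n/2}\|F\|_\infty\qquad(i,n\in\{0,1\}).$$
Interpolating between $i=0$ and $i=1$,
$$
\|\delta_\xi S(s)\nabla^nF\|_\infty\lesssim\Big(\frac{|\xi|}{\sqrt{\nu s^3}}\Big)^{1/6}(\nu s)^{-n/2}\|F\|_\infty . \tag{14}
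$$

Put $t_1=\kappa^2t/2$ and $R=\sqrt{\nu t_1}$. Then $R\le\ell(t)$ and $Rt_1\le\ell(t)$. For $t-t_1\le s\le t$, let $P(s)$ be the trajectory of $(y,0)+\bar u$ with $P(t)=(x,y)$. If there is a boundary, (9) gives $|\bar u^2|\le\beta\operatorname{dist}(\cdot,\partial D)$. So $P(s)$ stays at distance at least $4e^{-\beta_0}\kappa\sqrt{\nu t}>2R$ from it.

In the coordinates $P'=(x',y')$, put
$$\tilde\theta=\theta(s,P(s)+P'),\qquad \tilde u=u(s,P(s)+P')-\bar u(s,P(s)).$$
Then $\operatorname{div}\tilde u=0$ and $(\partial_s+y'\partial_{x'}+\tilde u\cdot\nabla-\nu\Delta)\tilde\theta=0$.

Let $\phi=\phi_0(x'/\ell(t))\,\phi_0(y'/R)$, where $\phi_0\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. By (9), $|\tilde u|\lesssim U$ on the support of $\phi$. On the whole plane,
$$
(\partial_s+y'\partial_{x'}-\nu\Delta)(\phi\tilde\theta)=F_0-\operatorname{div}F_1,
$$
$$
F_0=\tilde\theta\,(y'\partial_{x'}\phi+\tilde u\cdot\nabla\phi+\nu\Delta\phi),\qquad F_1=\tilde\theta\,(\phi\tilde u+2\nu\nabla\phi).
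$$
These satisfy $|F_0|\lesssim aV/t_1$ and $|F_1|\lesssim aV\sqrt{\nu/t_1}$. Duhamel's formula on $[t-t_1,t]$ and (14) give
$$
\|\delta_\xi(\phi\tilde\theta)(t)\|_\infty\lesssim aV\Big(\frac{|\xi|}{\sqrt\nu}\Big)^{1/6}\Big(t_1^{-1/4}+\int_0^{t_1}\big(t_1^{-1}s^{-1/4}+t_1^{-1/2}s^{-3/4}\big)\,ds\Big)\lesssim aV\Big(\frac{|\xi|}{\sqrt{\nu t_1^3}}\Big)^{1/6}.
$$
Evaluating at $P'=0$ proves the lemma. ∎

## 5. Proof of Theorem 1

Assume $\epsilon\le\nu^{1/3}$, and let $t_*<\infty$ satisfy (10). We show that then $\int_0^{t_*}\beta\lesssim\epsilon\nu^{-1/3}$.

**Step 1: decay.** Write $\omega=\sum_j\omega_j$, where $\mathcal L\omega_j=0$, $\omega_j=0$ on the boundary, and $\omega_j(0)=\chi_j\omega_0$. Let $a_j=\|\chi_j\omega_0\|_\infty$. Then $|\omega_j|\le a_j$ and $\sum_ja_j\le2\epsilon$. Lemma 5, with $\partial_yg\ge t/2$, gives
$$
\|\omega_j\|_\infty\lesssim\frac{a_j}{\ell},\qquad\|\omega_j\|_*\lesssim\frac{a_j}{t},\qquad\big\||\omega_j|^{1/2}\big\|_*\lesssim\frac{(a_j\ell)^{1/2}}{t}. \tag{15}
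$$
Hence $\|\omega\|_\infty\lesssim\epsilon/\ell$ and $\|\omega\|_*\lesssim\epsilon/t$. Interpolation with $\|\omega\|_1\le\epsilon$ gives the $L^q$ bounds. Integrating (7) in $r$ gives
$$
\|u\|_\infty\lesssim\epsilon\,\frac{\log(2+t)}{1+t},\qquad\|\partial_x\bar u\|_\infty\lesssim\frac{\epsilon}{(1+t)\ell}. \tag{16}
$$
So (4) holds on $(0,t_*]$.

**Step 2: the small-scale velocity.** Put
$$
\tau=\nu^{1/3}t,\qquad\Lambda=\tau^{1/4}+\tau^{-1/4},\qquad N=1+\sup_{0<t\le t_*}\frac{t\,\|u-\bar u\|_\infty}{\epsilon\Lambda}.
$$
The number $N$ is finite because $\|u-\bar u\|_\infty\lesssim\epsilon$. We have $\ell\lesssim\Lambda^6$ and $\ell/\sqrt{\nu t^3}\lesssim\Lambda^6$. In Lemma 6, Step 1 gives $U\lesssim N\Lambda\epsilon/t$. Since $\epsilon/\sqrt{\nu t}\le\tau^{-1/2}$, it follows that $V\lesssim N\Lambda^3$.

Let $\varrho=|\xi|/\ell\in(0,1]$, and choose $\kappa=\varrho^{1/6}$. Where $\operatorname{dist}(y,\partial D)\ge4\kappa\sqrt{\nu t}$, Lemma 6 gives $|\delta_\xi\omega_j|\lesssim a_jN\Lambda^4\varrho^{1/12}$. At such points,
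$$
|\delta_\xi\omega_j(x,y)|\lesssim\big(a_jN\Lambda^4\varrho^{1/12}\big)^{1/2}\Big(|\omega_j(x+\xi,y)|^{1/2}+|\omega_j(x,y)|^{1/2}\Big).
$$
The remaining values of $y$ form a set of measure at most $8\kappa\sqrt{\nu t}\lesssim\kappa\ell/t$. Integrating in $y$ and using (15),
$$
\|\delta_\xi\omega_j\|_*\lesssim\frac{a_j}{t}\Big(N^{1/2}\Lambda^2\ell^{1/2}\varrho^{1/24}+\kappa\Big)\lesssim\frac{a_j}{t}\,N\Lambda^5\Big(\frac{|\xi|}{\ell}\Big)^{1/24}.
$$
For $|\xi|>\ell$ the last bound follows directly from (15).

Sum over $j$, and apply (7) and (8):
$$
\|u-\bar u\|_\infty\lesssim\frac\epsilon t\int_0^\ell\min\Big\{1,\,N\Lambda^5\Big(\frac r\ell\Big)^{1/24}\Big\}\frac{dr}{r}\lesssim\frac\epsilon t\,(1+\log N+\log\Lambda).
$$
Thus $N\lesssim1+\log N$, and so $N\lesssim1$.

**Step 3: closing.** Step 2, (16) and $\|u-\bar u\|_\infty\lesssim\epsilon$ give $\beta\lesssim\epsilon\Lambda/\ell$. Therefore
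$$
\int_0^{t_*}\beta\,dt\lesssim\epsilon\nu^{-1/3}\int_0^\infty\frac{\tau^{1/4}+\tau^{-1/4}}{(1+\tau^3)^{1/2}}\,d\tau\lesssim\epsilon\nu^{-1/3}.
$$
If $\epsilon\le c\nu^{1/3}$ with $c$ small, this is at most $\beta_0/2$. By continuity of $t_*\mapsto\int_0^{t_*}\beta$, (10) holds for every $t_*$. Step 1 now proves the theorem. ∎

## 6. Proof of Theorem 2

Let $y_0=1$ on the half-plane, and $y_0=0$ otherwise. Note that $0\le\chi\le1$ and $\int\chi=1$. For an absolute constant $L\le\frac14$, to be chosen, take
$$
\omega_0=-\epsilon\,\chi\Big(\frac xL\Big)\,\chi\Big(\frac{y-y_0}{\epsilon L}\Big),\qquad M=\|\omega_0\|_1=\epsilon^2L^2 .
$$
Then $\|\omega_0\|_X\le3\epsilon$. The function $\rho=-\omega$ satisfies $0\le\rho\le1$ and $\int\rho\le M$. Also $\psi=\int G(\cdot,P')\rho(P')\,dP'$, where $G$ is the Dirichlet Green function of $-\Delta$. On the plane, $G=-\frac1{2\pi}\log|P-P'|$. Define
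$$
I=\int(y-y_0)^2\rho,\qquad E=I-\int\rho\psi,\qquad n(x)=\int_D\rho\,dy .
$$
Until $L$ is chosen, all constants are independent of $L$.

**Upper bound for $E$.** Put $\Psi=\psi-\frac12(y-y_0)^2$. Then
$$
\partial_t\rho=-\nabla^\perp\Psi\cdot\nabla\rho-y_0\partial_x\rho+\nu\Delta\rho,\qquad \dot E=-2\int\Psi\,\partial_t\rho .
$$
The first transport term contributes zero by integration by parts. The second contributes zero because $E$ is invariant under translation in $x$.

We have $\Delta\Psi=-1-\rho$. On the boundary, $\Psi=-\frac12$, $\rho=0$, and the outward derivative $\partial_{\mathbf n}\rho$ is nonpositive. Green's formula gives
$$
\dot E=2\nu\int\rho(1+\rho)+\nu\int_{\mathbb R\times\partial D}\partial_{\mathbf n}\rho\le4\nu M .
$$
Initially $I\le M^2$. For points $P,P'$ in the support of $\omega_0$ we have $G\ge\frac1{2\pi}\log\frac1L-C$. Hence
$$
E(t)\le\Big(C-\frac1{2\pi}\log\frac1L\Big)M^2\qquad\text{for }0\le t\le M/\nu . \tag{17}
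$$

**Upper bound for the interaction.** On all three domains,
$$
G(P,P')\le\frac1{2\pi}\log^+\frac1{|x-x'|}+C\big(1+|y-y_0|+|y'-y_0|\big).
$$
This is clear on the plane. On the half-plane it follows from $G=\frac1{4\pi}\log(1+4yy'/|P-P'|^2)$. The Green function of the channel is bounded by that of the half-plane $\{y>-1\}$.

Since $\log^+(1/|x|)\in L^{5/2}$ and $M\le1$,
$$
\int\rho\psi\le C\big(M\|n\|_{5/3}+M^2+M^{3/2}I^{1/2}\big)\le CM\|n\|_{5/3}+CM^2+\tfrac12I .
$$
Combine this with (17), and fix $L$ small. For $0\le t\le M/\nu$ we obtain
$$
I+M^2\lesssim M\|n\|_{5/3}. \tag{18}
$$

**Conclusion.** By (18), $\|n\|_{5/3}\gtrsim M$. Since $\|n\|_1\le M$, it follows that $\|\omega\|_*=\|n\|_\infty\gtrsim M$.

For each $x$ and each $R>0$,
$$n(x)\le(2R)^{1/2}\|\rho(x,\cdot)\|_2+R^{-2}\int(y-y_0)^2\rho\,dy .$$
Optimizing in $R$ and applying Hölder's inequality in $x$ gives $\|n\|_{5/3}^5\lesssim\|\rho\|_2^4\,I$. By (18),
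$$\|\rho\|_2^4\gtrsim\|n\|_{5/3}^4/M\gtrsim M^3.$$
Finally, $\|\rho\|_\infty\ge\|\rho\|_2^2/M\gtrsim M^{1/2}$. As $M\approx\epsilon^2$, the theorem follows. ∎

**Remark 7.** Let $\epsilon=K\nu^{1/3}\le1$ with $K\ge1$. Using $\langle k/\nu\rangle^{-1/3}\le\nu^{1/3}|k|^{-1/3}$, the data above satisfy
$$\|\omega_0\|_{AB}\lesssim\epsilon^{3/2}=K^{3/2}\nu^{1/2}.$$
Suppose the left side of (2) is at most $C_*\|\omega_0\|_{AB}$. At $t=c_0K^2\nu^{-1/3}$, splitting frequencies at $|k|=K^{-2}\ge\nu$ gives $\|\omega(t)\|_2^2\lesssim_c C_*^2\epsilon^3K^{-4/3}$. Theorem 2 then forces $C_*\gtrsim_cK^{2/3}$. So the exponent $1/2$ is optimal in the norm of [1].

## 7. Proof of Theorem 3

### 7.1 Setup

Let $f(t,z,y)=\omega(t,z+ty,y)$, with Fourier variable $\zeta=(k,\eta)$. Put $\Delta_t=\partial_z^2+(\partial_y-t\partial_z)^2$ and $p=k^2+(\eta-kt)^2$. Then
$$
\partial_tf+v\cdot\nabla f=\nu\Delta_tf,\qquad v=\nabla^\perp\Delta_t^{-1}f .
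$$
For a function $G(\zeta)$, write
$$[G](\eta)=\|G(\cdot,\eta)\|_{L^2_k}+\|G(\cdot,\eta)\|_{L^\infty_k}.$$

With $k_0=t\eta/\langle t\rangle^2$, we have $p=\langle t\rangle^2(k-k_0)^2+\eta^2/\langle t\rangle^2$. The two expressions for $p$ give
$$
\int\frac{|\eta|}{p}\,dk=\pi,\qquad \langle t\rangle|k|\lesssim|\eta|+\sqrt p,\qquad p^{-1/2}\le\langle t\rangle^{-1/2}|\eta|^{-1/4}|k-k_0|^{-3/4}. \tag{19}
$$
Since $|k|^{-3/4}\in L^1+L^2$, it follows that
$$
\langle t\rangle^{1/2}\Big\|\frac{G}{\sqrt p}\Big\|_{L^1_k}+\langle t\rangle\Big\|\frac{kG}{p}\Big\|_{L^1_k}+\Big\|\frac{\eta G}{p}\Big\|_{L^1_k}\lesssim(1+|\eta|^{-1/4})\,[G]. \tag{20}
$$

Define
$$
Q=\nu\int_0^tp\,ds,\qquad\Phi=\sqrt{1+Q},\qquad A=e^\Phi,\qquad W=\langle\zeta\rangle^3A,\qquad\mathcal N(t)=\big\|[W\hat f(t)]\big\|_{L^2_\eta}.
$$
In convolutions we write $\zeta=\zeta'+\zeta''$, and primes denote evaluation at $\zeta'$ or $\zeta''$.

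Since $Q$ is a nonnegative quadratic form in $\zeta$, we have $|\Phi-\Phi''|\le\sqrt{Q'}\le\Phi'$. This and direct computation give
$$
A\le A'A'',\quad|A-A''|\le\sqrt{Q'}\,A'A'',\quad\partial_t\Phi\le\frac\nu2p,\quad\frac{\nu k^2t^3}{12}\le Q\le\nu t(p+\eta^2). \tag{21}
$$
Let $T=\nu^{-1/3}$. We prove $\mathcal N\lesssim\epsilon$, first on $[0,T]$ and then on $[T,\infty)$.

### 7.2 The interval $[0,T]$

We also write $W$ and $\sqrt p$ for the corresponding Fourier multipliers.

**Lemma 8.** *For any function $\theta$,*
$$
\|W(v\cdot\nabla\theta)-v\cdot\nabla W\theta\|_2+\|W(v^1\theta)\|_2\lesssim\mathcal N\big(\|W\theta\|_2+\sqrt{\nu t}\,\|\sqrt p\,W\theta\|_2\big).
$$

*Proof.* Put $\mathcal K=(1+|\eta'|/p')(\langle\zeta'\rangle^{-2}+\langle\zeta''\rangle^{-2})$. We claim that, for any $\Theta$,
$$
\Big\|\int\mathcal K\,|W\hat f|(\zeta')\,|\Theta(\zeta'')|\,d\zeta'\Big\|_2\lesssim\mathcal N\|\Theta\|_2 . \tag{22}
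$$
For the summand $1$, use Young's inequality and $\langle\zeta\rangle^{-2}\in L^2(\mathbb R^2)$. For the summand $|\eta'|/p'$, (19) gives $\|\eta p^{-1}W\hat f\|_{L^2_\eta L^1_k}\le\pi\mathcal N$. Apply Young's inequality in $k$, and then in $\eta$ using $\langle\eta\rangle^{-2}\in L^2(\mathbb R)$. This proves (22).

As a bilinear expression in $W\hat f$ and $W\hat\theta$, the commutator has a symbol of modulus
$$\frac{|\zeta'\wedge\zeta''|}{p'}\cdot\frac{|W-W''|}{W'W''}.$$
By (21),
$$
\frac{|W-W''|}{W'W''}\lesssim\frac{|\zeta'|\,(\langle\zeta'\rangle^2+\langle\zeta''\rangle^2)}{\langle\zeta'\rangle^3\langle\zeta''\rangle^3}+\frac{\sqrt{Q'}}{\langle\zeta'\rangle^3}.
$$
For the first term, use $|\zeta'\wedge\zeta''|\le|\zeta'||\zeta''|$ and $|\zeta'|^2/(\langle\zeta'\rangle p')\le1+|\eta'|/p'$. Its contribution to the symbol is $\lesssim\mathcal K$.

For the second term, use $|\zeta'\wedge\zeta''|\le\sqrt{p'p''}$, which holds because shears preserve area. By (21),
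$$\sqrt{Q'/p'}\le\sqrt{\nu t}\,\big(1+|\eta'|/\sqrt{p'}\big)\lesssim\sqrt{\nu t}\,\langle\zeta'\rangle\big(1+|\eta'|/p'\big).$$
So this contribution is $\lesssim\sqrt{\nu t}\,\sqrt{p''}\,\mathcal K$.

The symbol of $W(v^1\theta)$ has modulus $|\eta'|W/(p'W'W'')\lesssim\mathcal K$. Now apply (22). ∎

Write $f=\sum_jf_j$, where $(\partial_t+v\cdot\nabla-\nu\Delta_t)f_j=0$ and $f_j(0)=\chi_j\omega_0$. The function $\tilde f_j=(z-j)f_j$ solves
$$
(\partial_t+v\cdot\nabla-\nu\Delta_t)\tilde f_j=v^1f_j-2\nu\big(\partial_z-t(\partial_y-t\partial_z)\big)f_j .
$$
The symbol of the last term is at most $2\nu\langle t\rangle\sqrt p$ in modulus. Put
$$E_j=\|Wf_j\|_2^2+\|W\tilde f_j\|_2^2,\qquad \Sigma=\sum_jE_j^{1/2}.$$
Then $\Sigma(0)\lesssim\epsilon$.

To justify the estimates below, first replace $\Phi$ by $\min(\Phi,n)$. This preserves (21) and Lemma 8. Since $\omega\in L^\infty_{loc}(L^1\cap H^3)$, we have $v\in L^\infty$ and $\nabla v\in H^3$, locally uniformly in time. The usual linear $H^3$ estimate then gives $E_j(t)\le C'E_j(0)$ on $[0,T]$, where $C'$ may depend on $n$, $\nu$ and $\omega$ but not on $j$. So $\Sigma$ is finite and continuous. The bounds below are uniform in $n$, and we let $n\to\infty$ at the end.

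For $t\le T$ we have $|\partial_k\Phi|\le(\nu t+\nu t^3/3)^{1/2}\le2$, so $|\partial_kW|\lesssim W$. Apply the embedding $H^1(\mathbb R_k)\subset L^\infty$ to $e^{ijk}W\hat f_j$, take the $L^2_\eta$ norm, and sum in $j$. This gives $\mathcal N\lesssim\Sigma$.

Since $\operatorname{div}v=0$, only the commutator contributes to the transport term in the energy identity. Let $\mathcal D_j=\|\sqrt pWf_j\|_2^2+\|\sqrt pW\tilde f_j\|_2^2$. By Lemma 8 and $\partial_t\Phi\le\nu p/2$,
$$
\dot E_j+\nu\mathcal D_j\le C\mathcal NE_j+C\big(\sqrt{\nu t}\,\mathcal N+\nu\langle t\rangle\big)(E_j\mathcal D_j)^{1/2}.
$$
Therefore
$$\dot E_j\le C\big(\mathcal N+t\mathcal N^2+\nu\langle t\rangle^2\big)E_j .$$
As long as $\Sigma\le\nu^{1/3}$ and $t\le T$, the time integral of the bracket is $O(1)$. Then $\Sigma\le C\epsilon$. For $\epsilon\le c\nu^{1/3}$ with $c$ small, continuity gives
$$
\mathcal N(t)\lesssim\epsilon\qquad(0\le t\le T). \tag{23}
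$$

### 7.3 The interval $[T,\infty)$

Use the Banach norm
$$
\|f\|_{\mathcal Z}=\|F\|_{L^2_\eta},\qquad F(\eta)=\sup_{t\ge T}\,[W\hat f(t)](\eta).
$$
Write Duhamel's formula from time $T$ as $f=f^{\rm lin}+B(f,f)$. By (21),
$$W(t)\,e^{-\nu\int_s^tp}\le W(s)\,e^{-\frac\nu2\int_s^tp}.$$
In particular, $\|f^{\rm lin}\|_{\mathcal Z}\le\mathcal N(T)\lesssim\epsilon$.

Write the nonlinearity as $\partial_x(u^1\omega)+\partial_y(u^2\omega)$. For $g_1,g_2\in\mathcal Z$ we get
$$
W\big|\widehat{B(g_1,g_2)}\big|(t)\lesssim\int_T^te^{-\frac\nu2\int_s^tp}\big(|k|H_1(s)+\sqrt{p(s)}\,H_2(s)\big)\,ds,
$$
where
$$
H_1=W\cdot\big((p^{-1/2}|\hat g_1|)*|\hat g_2|\big),\qquad H_2=W\cdot\big((|k|p^{-1}|\hat g_1|)*|\hat g_2|\big).
$$

Let $F_1,F_2$ be the functions $F$ associated with $g_1,g_2$. We have $W\lesssim W'W''(\langle\eta'\rangle^{-3}+\langle\eta''\rangle^{-3})$. Young's inequality in $k$ and (20) give
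$$
[H_1(s)]\lesssim s^{-1/2}\mathcal B,\qquad[H_2(s)]\lesssim s^{-1}\mathcal B,
$$
$$
\mathcal B(\eta)=\int\big(\langle\eta'\rangle^{-3}+\langle\eta''\rangle^{-3}\big)\big(1+|\eta'|^{-1/4}\big)F_1(\eta')F_2(\eta'')\,d\eta' .
$$
Since $|\eta|^{-1/4}\in L^2_{loc}$, Young's inequality gives $\|\mathcal B\|_2\lesssim\|F_1\|_2\|F_2\|_2$.

For the time integrals we use
$$\int_s^tp\ge k^2\Big((t-s)+\frac{(t-s)^3}{12}\Big),\qquad\int_T^tp(s)\,e^{-\nu\int_s^tp}\,ds\le\frac1\nu .$$
Applying the first to the $H_1$ term, and Cauchy–Schwarz with the second to the $H_2$ term,
$$
W\big|\widehat{B(g_1,g_2)}\big|(t)\lesssim\nu^{-1/2}\int_T^t\frac{H_1(s)\,ds}{\sqrt{(t-s)+(t-s)^3}}+\nu^{-1/2}\Big(\int_T^tH_2(s)^2\,ds\Big)^{1/2}.
$$
The kernel in the first integral is integrable on $(0,\infty)$. By Minkowski's inequality, the $[\,\cdot\,]$ norm of the right side is $\lesssim(\nu T)^{-1/2}\mathcal B=\nu^{-1/3}\mathcal B$, uniformly in $t$. Hence
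$$
\|B(g_1,g_2)\|_{\mathcal Z}\lesssim\nu^{-1/3}\|g_1\|_{\mathcal Z}\|g_2\|_{\mathcal Z}.
$$

For $\epsilon\le c\nu^{1/3}$, the contraction principle gives a solution with $\|f\|_{\mathcal Z}\lesssim\epsilon$. Its velocity is bounded, by (20). Its vorticity solves a linear advection–diffusion equation with datum $\omega(T)\in L^1\cap L^\infty$, so it stays in $L^1\cap L^\infty$. By uniqueness it is our solution. Together with (23), this gives $\mathcal N(t)\lesssim\epsilon$ for all $t\ge0$.

### 7.4 Conclusion

By (21), the symbol of $\mathcal A$ is at most $A$. This gives the first term of (5).

In the sheared variables, $|\widehat{\partial_xu}|^2=k^2|\hat f|^2/p$. By (19),
$$
\langle t\rangle^2\|\mathcal A\Gamma^2\partial_xu\|_2^2\lesssim\iint\Big(1+\frac{|\eta|}{p}\Big)|W\hat f|^2\,dk\,d\eta\lesssim\mathcal N^2 .
$$
This completes (5).

For (6), put $F_*(\eta)=\sup_{t\ge0}\|A\hat f(t,\cdot,\eta)\|_{L^\infty_k}$. We claim that $\|F_*\|_2\lesssim\epsilon$. The times $t\ge T$ are covered by the $\mathcal Z$ norm. For $t\le T$, use
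$$\partial_t(A|\hat f|)\le C\,(A|\hat v|)*(A|\zeta||\hat f|),\qquad\|A\hat v\|_{L^1}\lesssim\mathcal N,$$
where the second bound follows from (20). So these times contribute at most $C\epsilon+C\int_0^T\mathcal N^2\,dt\lesssim\epsilon$. This proves the claim. Since $\int_0^\infty k^2p^{-1}\,dt\le\pi$, (6) follows.

Finally, we have
$$\tfrac13\nu^{1/3}|k|^{2/3}t\le1+\sqrt{\nu t^3/12}\,|k|,\qquad\langle k/\nu\rangle^{-1/3}|\eta-kt|\le|\eta|+\nu^{1/3}|k|^{2/3}t .$$
For $c\le\frac13$, the multipliers $\mathcal M_0$, $\mathcal M_1$ and $e^{c\nu^{1/3}|D_x|^{2/3}t}$ are therefore bounded by $C(J)\,\mathcal A\Gamma^2$. So (5) and (6) imply (2) and (3). ∎
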